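\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mult}{\operatorname{mult}}
\title{\uppercase{Nagata's theorem over the rational numbers}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For every $s\geq4$, we construct $s^2$ points of the plane with rational coordinates
which satisfy Nagata's strict inequality for all curves.
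Moreover, every linear system with equal multiplicities at these points has the expected dimension.
Both properties were known for very general points.
We also give explicit configurations, including $s^n$ integral points of $n$-space
which satisfy the analogue of Nagata's inequality for equal multiplicities.
\end{abstract}

\section{Introduction}

In his work on Hilbert's fourteenth problem, Nagata \cite{Nagata} conjectured that
$r\geq10$ generic points $P_1,\ldots,P_r$ of the plane satisfy
\begin{equation}\label{eq:Nagata}
\sum_{i=1}^r\mult_{P_i}C<\sqrt r\,\deg C\qquad\text{for every plane curve }C,
\end{equation}
and he proved it when $r$ is a square.
For a square number of general points, Evain \cite{Evain07} and Ciliberto and Miranda \cite{CM}
showed further that each linear system with equal multiplicities has the expected dimension.
Evain \cite{Evain05} also extended Nagata's theorem to $s^n$ points of $\PP^n$.
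A proof of \eqref{eq:Nagata} for all $r\geq10$ and very general points was recently given in \cite{OpenAI};
see also \cite{Eckl,Tevelev}.

In this paper, we ask whether the points can have rational coordinates.
The results above do not answer this.
Each choice of a degree and multiplicities excludes a proper closed set of configurations,
and countably many such sets may contain every configuration defined over $\overline\Q$.
For a square $r$, the weak form of \eqref{eq:Nagata}, with $\leq$ in place of $<$, holds for a square grid.
The difficulty is to exclude equality in all degrees at once, and this strictness is what Nagata's application needs.

For nine points, the corresponding question is governed by a non-torsion point on a cubic,
and Steinberg \cite{Steinberg} used this to obtain examples over $\Q$.
Sixteen points satisfying \eqref{eq:Nagata} lie on no quartic, so that this argument has no direct analogue.
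To our knowledge, no configuration over a number field was known to satisfy \eqref{eq:Nagata}, for any $r\geq10$.
We settle the question for all the values of $r$ in Nagata's theorem.

\begin{theorem}[cf.\ Theorem~\ref{thm:main}]\label{thm:A}
Let $s\geq2$ and $r=s^2$. There exist distinct points $P_1,\ldots,P_r\in\Q^2$ with the following properties.
\begin{itemize}
\item[$(1)$] For all $d,m\geq1$, the polynomials of degree at most $d$ with multiplicity at least $m$ at every $P_i$
form a vector space of dimension
\[
\max\left\{0,\ \binom{d+2}2-r\binom{m+1}2\right\}.
\]
\item[$(2)$] If $s\geq4$, then \eqref{eq:Nagata} holds for every curve $C\subset\PP^2_{\mathbb C}$.
\end{itemize}
Such configurations are dense in $(\mathbb R^2)^r$, and they include a subset of positive density of $(\Z^2)^r$.
\end{theorem}

For the inequality alone, the points can be written down.

\begin{theorem}[cf.\ Theorem~\ref{thm:explicit}]\label{thm:B}
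$(1)$ The sixteen points $(\alpha,\ \alpha^4+5/\alpha)$, where $\alpha^{16}=\alpha+1$, satisfy \eqref{eq:Nagata}.

$(2)$ Let $n,s\geq2$ satisfy $(n-1)(s-1)\geq3$, and let $p\geq s$ be an odd prime.
In the grid $\{0,1,\ldots,s-1\}^n$, replace each of the $n$ unit vectors $e_j$ by $(1+p)e_j$.
Then every complex hypersurface with multiplicity at least $m$ at the resulting $s^n$ points has degree greater than $sm$.
\end{theorem}

We do not settle the case where $r$ is not a square; see Remark~\ref{rem:limits}.

The proof goes as follows.
We choose points which form a complete intersection modulo a prime $p$, but not modulo $p^2$.
We then write the interpolation matrix in a basis of divided powers of the equations of the complete intersection.
After an invertible block is removed, the remaining matrix is divisible by $p$.
The quotient by $p$ reduces modulo $p$ to a matrix built from finitely many blocks which do not depend on $m$.
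Hence finitely many conditions modulo $p^2$ control all degrees and multiplicities.
Unequal multiplicities are handled by choosing a pencil all of whose members are integral.

The argument does not use the results on general points quoted above.
Its arithmetic input is the estimate for $p^j/j!$ behind the classical fact that a formal group over $\Z_p$
has no non-zero torsion point in $p\Z_p$ for odd $p$ (see \cite[Chapter~IV]{Silverman}).
Maulik and Poonen \cite{MP} used $p$-adic open sets to avoid a countable union of subvarieties in the case of N\'eron--Severi groups.
Pokora and Szemberg \cite{PS} used lifting from a finite field to bound the Seshadri constant of ten very general points.

\section{Preliminaries}\label{sec:pre}

Let $p$ be an odd prime, and let $\OO$ be a discrete valuation ring of characteristic zero with maximal ideal $p\OO$.
We denote its fraction field by $K$ and its residue field by $k$.
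Fix $n,s\geq2$, and put $r=s^n$ and $x=(x_1,\ldots,x_n)$.
We consider polynomials
\[
f_j=x_j^s+(\text{terms of total degree less than }s)\in\OO[x],\qquad 1\leq j\leq n,
\]
and points $P_1,\ldots,P_r\in\OO^n$ such that
\begin{equation}\label{eq:hyp}
\text{the reductions }\overline P_i\in k^n\text{ are distinct common zeros of }f_1,\ldots,f_n.
\end{equation}
Thus we can write
\[
f_j(P_i)=p\,c_j(i),\qquad c_j(i)\in\OO.
\]

Put $\Lambda=\{0,\ldots,s-1\}^n$.
For $\lambda\in\Lambda$ and $\nu\in\Z_{\geq0}^n$, the form of highest degree in $x^\lambda f^\nu$ is $x^{\lambda+s\nu}$.
Therefore
\begin{equation}\label{eq:basis}
\{x^\lambda f^\nu:\ \lambda\in\Lambda,\ |\lambda|+s|\nu|\leq d\}
\end{equation}
is a basis of the polynomials of degree at most $d$, over $K$ and over $k$.
In particular, the $x^\lambda$ form a basis of the $r$-dimensional algebra
\[
B=k[x]/(f_1,\ldots,f_n).
\]
By \eqref{eq:hyp}, evaluation at the $\overline P_i$ identifies $B$ with $k^r$.
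It follows that the matrix $(P_i^\lambda)_{i,\lambda}$ is invertible over $\OO$,
and so is the Jacobian matrix of $f=(f_1,\ldots,f_n)$ at each $P_i$.
We regard $c_j=(c_j(i)\bmod p)_i$ as an element of $B$.

Let $F_e\subset B$ be the image of the polynomials of degree at most $e$.
By \eqref{eq:basis}, it has the basis $\{x^\lambda:\lambda\in\Lambda,\ |\lambda|\leq e\}$.
Put $N=n(s-1)$, and let $\rho:B\to k$ be the coefficient of $(x_1\cdots x_n)^{s-1}$.
The following is a form of the Cayley--Bacharach theorem.

\begin{lemma}\label{lem:dual}
The pairing $(u,v)\mapsto\rho(uv)$ on $B$ is perfect, and the orthogonal complement of $F_e$ is $F_{N-1-e}$.
\end{lemma}

\begin{proof}
For $\mu\in\Lambda$, put $\mu^*=(s-1,\ldots,s-1)-\mu$.
Since $\rho$ vanishes on $F_{N-1}$, we have $\rho(x^\lambda x^{\mu^*})=0$ when $|\lambda|<|\mu|$.
If $|\lambda|=|\mu|$ and $\lambda\neq\mu$, some exponent of $x^{\lambda+\mu^*}$ is at least $s$,
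and this monomial again lies in $F_{N-1}$.
For $\lambda=\mu$ the value is one.
Thus the matrix $(\rho(x^\lambda x^{\mu^*}))$ is unitriangular.
The spaces $F_e$ and $F_{N-1-e}$ are orthogonal, and the involution $\mu\mapsto\mu^*$ shows that their dimensions add up to $r$.
\end{proof}

Let $\mathfrak m_i\subset K[x]$ be the ideal of $P_i$. For $d,m\geq1$, we consider the interpolation map
\[
\Phi_{d,m}:K[x]_{\leq d}\longrightarrow\bigoplus_{i=1}^rK[x]/\mathfrak m_i^m.
\]
Its rank does not change when $K$ is extended.
For $0\leq a<s$, we compare $\Phi_{sm+a,m}$ with the $k$-linear map
\[
\Psi_{a,m}:\bigoplus_{|\nu|=m}F_a\longrightarrow\bigoplus_{|\nu|=m-1}B/F_{s+a},
\qquad
(q_\nu)_\nu\longmapsto\Bigl(\sum_{j=1}^nc_j\,q_{\nu+e_j}\Bigr)_\nu .
\]

\begin{proposition}\label{prop:key}
Let $d,m\geq1$, and put $a=d-sm$.
\begin{itemize}
\item[$(1)$] If $a<0$, or if $0\leq a<s$ and $\Psi_{a,m}$ is injective, then $\Phi_{d,m}$ is injective.
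\item[$(2)$] Assume that $n=2$. If $a\geq s-2$, or if $0\leq a\leq s-3$ and $\Psi_{a,m}$ is surjective,
then $\Phi_{d,m}$ is surjective.
\end{itemize}
\end{proposition}

\begin{proof}
First we choose lattices in the source and the target.
Let $T=(T_1,\ldots,T_n)$ be variables, and put
\[
D=\bigoplus_\nu\OO\,\frac{T^\nu}{\nu!}\subset K[T].
\]
This module is stable under multiplication by $\OO[T]$ and under the derivations $\partial_j=\partial/\partial T_j$.
Let $\overline D$ be its quotient by the terms of degree at least $m$.
It is an $\OO[[T]]$-module and a lattice in $K[T]/(T)^m$.

Let $V\subset K[x]_{\leq d}$ be the lattice spanned by the $x^\lambda f^\nu/\nu!$ with $|\lambda|+s|\nu|\leq d$.
We write its elements as
\[
G=\sum_{\lambda\in\Lambda}x^\lambda G_\lambda(f),\qquad G_\lambda\in D.
\]
At $P_i$, we use the formal coordinates $T=f(x)-p\,c(i)$.
As the Jacobian matrix is invertible over $\OO$, we have $x=w_i(T)$ with $w_i\in\OO[[T]]^n$ and $w_i(0)=P_i$.
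In these coordinates, the $i$-th component of $\Phi_{d,m}(G)$ is
\begin{equation}\label{eq:Phi}
\sum_\lambda w_i(T)^\lambda\,G_\lambda\bigl(T+p\,c(i)\bigr)\mod (T)^m.
\end{equation}

For $|\nu|\geq2$, we have
\[
v_p\Bigl(\frac{p^{|\nu|}}{\nu!}\Bigr)\geq|\nu|-\frac{|\nu|-1}{p-1}\geq\frac{|\nu|+1}2>1.
\]
Since $\partial^\nu D\subset D$, Taylor's formula gives
\begin{equation}\label{eq:Taylor}
G_\lambda\bigl(T+p\,c(i)\bigr)\equiv G_\lambda(T)+p\sum_jc_j(i)\,\partial_jG_\lambda(T)\mod p^2D.
\end{equation}
In particular, $\Phi_{d,m}$ maps $V$ into $\overline D^{\,r}$.

Put $W=\bigoplus_{\lambda\in\Lambda}\overline D$.
The matrix $\Omega=(w_i(T)^\lambda)_{i,\lambda}$ has invertible constant term $(P_i^\lambda)$,
so that it defines an isomorphism $W\to\overline D^{\,r}$.
Let $\tau:V\to W$ send $G$ to the family of the truncations of the $G_\lambda$.
From \eqref{eq:Phi} and \eqref{eq:Taylor}, we get
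\[
\Omega^{-1}\Phi_{d,m}=\tau+p\,\Theta,
\]
where $\Theta:V\to W$ is $\OO$-linear and
\begin{equation}\label{eq:Theta}
\Theta(G)\equiv\Omega^{-1}\Bigl(\sum_{\lambda,j}c_j(i)\,w_i(T)^\lambda\,\partial_jG_\lambda\Bigr)_i\mod pW.
\end{equation}

Next we remove an invertible block.
The bases of $V$ and $W$ are indexed by the pairs $(\lambda,\nu)$ with $|\lambda|+s|\nu|\leq d$ and with $|\nu|<m$, respectively.
Write $V=U\oplus V'$ and $W=U\oplus W'$, where $U$ corresponds to the pairs satisfying both conditions,
and $V'$, $W'$ correspond to the remaining pairs.
Then $\tau$ is the identity on $U$ and is zero on $V'$. Hence
\[
\Omega^{-1}\Phi_{d,m}=
\begin{pmatrix}1+p\Theta_{11}&p\Theta_{12}\\ p\Theta_{21}&p\Theta_{22}\end{pmatrix}.
\]
The upper left block is invertible over $\OO$, and its Schur complement is
\[
p\bigl(\Theta_{22}-p\,\Theta_{21}(1+p\Theta_{11})^{-1}\Theta_{12}\bigr):V'\longrightarrow W'.
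\]
Therefore $\Phi_{d,m}$ is injective, or surjective, over $K$ whenever $\Theta_{22}$ is so modulo $p$.

It remains to identify $\Theta_{22}$ modulo $p$.
If $a<0$, then $V'=0$.
If $0\leq a<s$, then $V'$ corresponds to the pairs with $|\nu|=m$ and $|\lambda|\leq a$.
Thus $V'/pV'$ is the source of $\Psi_{a,m}$.
For $G\in V'$, each $\partial_jG_\lambda$ is homogeneous of degree $m-1$.
A power series acts on this part of $\overline D$ through its constant term.
So we may replace $w_i(T)$ by $P_i$ in \eqref{eq:Theta}, both in the sum and in $\Omega$.
Modulo $p$, the matrix $(P_i^\lambda)$ is the identification of $B$ with $k^r$.
Moreover,
\[
\partial_j\frac{T^{\nu+e_j}}{(\nu+e_j)!}=\frac{T^\nu}{\nu!}.
\]
Hence $\Theta$ sends $(q_\nu)$ to $\sum_{|\nu|=m-1}\bigl(\sum_jc_jq_{\nu+e_j}\bigr)T^\nu/\nu!$ modulo $p$,
where $W/pW$ is identified with $B\otimes_{\OO}\overline D$.
The pairs in $W'$ with $|\nu|=m-1$ are those with $|\lambda|>s+a$.
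They span a direct summand of $W'/pW'$ which is the target of $\Psi_{a,m}$,
and $\Theta_{22}$ reduces to $\Psi_{a,m}$ followed by the inclusion of this summand.
This proves (1).

Assume that $n=2$ and $a\geq0$. Then $|\lambda|\leq2s-2$ for all $\lambda\in\Lambda$.
So $W'$ has no pair with $|\nu|\leq m-2$, and $W'=0$ if $a\geq s-2$.
This proves (2).
\end{proof}

\begin{corollary}\label{cor:key}
Assume that $c_1,\ldots,c_n$ are linearly independent in $B/F_s$.
Then, for every $m\geq1$, no non-zero polynomial of degree at most $sm$ has multiplicity at least $m$ at all the $P_i$.
\end{corollary}

\begin{proof}
We have $F_0=k$. An element of the kernel of $\Psi_{0,m}$ therefore satisfies $q_{\nu+e_j}=0$
for all $j$ and all $\nu$ with $|\nu|=m-1$, and so it is zero.
Now we apply Proposition~\ref{prop:key} (1).
\end{proof}

\section{Rational points with the generic Hilbert functions}

In this section, we assume that $n=2$, write $(x,y)$ for the coordinates, and take
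\begin{equation}\label{eq:pencil}
f_1=x^s-y,\qquad f_2=y^s-x-1.
\end{equation}
The common zeros are the points $(\alpha,\alpha^s)$ with $\alpha^r=\alpha+1$, where $r=s^2$.
We prove Theorem~\ref{thm:A} in the following form.

\begin{theorem}\label{thm:main}
Let $s\geq2$. For infinitely many primes $p$, there exist $Q_1,\ldots,Q_r\in\Z^2$, distinct modulo $p$,
such that any points $P_i\in Q_i+p^2\Z_{(p)}^2$ have the properties $(1)$ and $(2)$ of {\upshape Theorem~\ref{thm:A}}.
\end{theorem}

The last assertion of Theorem~\ref{thm:A} follows, since $p^2\Z_{(p)}$ is dense in $\mathbb R$ and contains $p^2\Z$.

\subsection{Proof of Theorem~\ref{thm:main}}

We begin with the linear algebra needed for (1).
Let $S_e$ be the space of polynomials in $x,y$ of degree at most $e$, over a given field.
Assume that $s\geq3$, and let $\xi,\eta$ be linear forms on $S_{s-3}$.
Let $a,b\geq0$ with $a+b=s-3$.
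For $q\in S_a$, we define $q\xi\in S_b^*$ by $(q\xi)(u)=\xi(qu)$, and similarly $q\eta$. Put
\[
M_{a,m}:S_a^{m+1}\longrightarrow(S_b^*)^m,\qquad
(q_0,\ldots,q_m)\longmapsto(q_l\,\xi+q_{l+1}\,\eta)_{0\leq l<m}.
\]

\begin{lemma}\label{lem:rank}
For every sufficiently large prime $p$, there exist $\xi,\eta$ over $\mathbb F_p$ such that
$M_{a,m}$ is injective or surjective for each $0\leq a\leq s-3$ and each $m\geq1$.
\end{lemma}

\begin{proof}
Put $A=\dim S_a$ and $A'=\dim S_b$.
We first reduce the assertion to finitely many conditions.
If $a\geq b$, it suffices that $q\mapsto q\xi$ be surjective, since we can then solve for $q_{m-1},\ldots,q_0$ in turn.
If $a<b$, it suffices that $M_{a,m}$ have maximal rank for $m\leq A$.
Indeed, $(A+1)A\leq AA'$, so that $M_{a,A}$ is then injective.
For $m>A$, any $A+1$ consecutive entries of an element of $\ker M_{a,m}$ form an element of $\ker M_{a,A}$, and hence they vanish.

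Each of these finitely many conditions is Zariski open in $(\xi,\eta)$.
We show that each is non-empty over $\Q$.
Then some integral pair $(\xi,\eta)$ satisfies all of them, and so does its reduction modulo any large prime.

Choose points $z_1,\ldots,z_{A'}\in\Q^2$ such that the evaluations $\delta_i$ at $z_i$ form a basis of $S_b^*$.
If $a\geq b$, then $\xi=\sum\delta_i$ has the required property.

Assume that $a<b$, and fix $m$.
Taking the $z_i$ general, we may also assume that any $A$ of them impose independent conditions on $S_a$.
Thus evaluation identifies $S_a$ with a subspace $E\subset\Q^{A'}$.
Put $e=A'-A$. For $I\subset\{1,\ldots,A'\}$, the vectors of $E$ supported on $I$ form a space of dimension $\max\{0,|I|-e\}$.

Divide $\{1,\ldots,A'\}$ into subsets $I_0,\ldots,I_m$, possibly empty, whose sizes differ by at most one.
Put $t_i=j$ for $i\in I_j$, and take
\[
\xi=-\sum_it_i\delta_i,\qquad\eta=\sum_i\delta_i.
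\]
The kernel of $M_{a,m}$ is defined by the equations $q_{l+1}(z_i)=t_iq_l(z_i)$.
Hence it is isomorphic to
\[
\{\gamma\in\Q^{A'}:\ (t_i^{\,l}\gamma_i)_i\in E\ \text{ for }0\leq l\leq m\}.
\]
By Vandermonde's determinant, this condition says that, for each $j$,
the vector which agrees with $\gamma$ on $I_j$ and vanishes elsewhere lies in $E$.
The sizes $|I_j|$ are all at most $e$ or all at least $e$. Therefore
\[
\dim\ker M_{a,m}=\sum_{j=0}^m\max\{0,|I_j|-e\}=\max\{0,(m+1)A-mA'\}.
\]
So $M_{a,m}$ has maximal rank.
\end{proof}

For (2), we use the following property of the pencil \eqref{eq:pencil}.

\begin{lemma}\label{lem:integral}
Assume that $s\geq3$ and $p\nmid s(s-1)$.
Over an algebraically closed field of characteristic $p$,
every member of the pencil of projective curves of degree $s$ spanned by $f_1$ and $f_2$ is integral.
\end{lemma}

\begin{proof}
The polynomials $f_1$ and $f_2$ are irreducible, being linear in one variable with a constant coefficient.
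Consider the curve $\Gamma$ defined by
\[
uf_1+vf_2=(ux^s-vx)+(vy^s-uy)-v,\qquad uv\neq0.
\]
It meets the line at infinity at $s$ distinct points, so that it is smooth there.
An affine singular point satisfies
\[
su\,x^{s-1}=v,\qquad sv\,y^{s-1}=u.
\]
Then $xy\neq0$, and the Hessian shows that the point is a node.
Substituting these relations in the equation of $\Gamma$, we get
$y=\gamma-vx/u$ with $\gamma=-sv/((s-1)u)\neq0$.
Thus $x$ is a common root of
\[
su\,x^{s-1}-v\qquad\text{and}\qquad sv\,(\gamma-vx/u)^{s-1}-u.
\]
These polynomials of degree $s-1$ are not proportional, because only the second has a term in $x^{s-2}$.
Hence $\Gamma$ is reduced, with at most $s-2$ nodes and no other singularity.
A reducible nodal curve of degree $s$ has at least $s-1$ nodes by B\'ezout's theorem.
Therefore $\Gamma$ is integral.
\end{proof}

\begin{lemma}\label{lem:unequal}
Keep the setting of {\upshape\S\ref{sec:pre}}, with $f_1,f_2$ as in \eqref{eq:pencil}.
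Assume that $s\geq4$, that $p\nmid s(s-1)$, and that $\Phi_{sm,m}$ is injective for all $m\geq1$.
Then $P_1,\ldots,P_r$ satisfy \eqref{eq:Nagata} over every extension of $K$.
\end{lemma}

\begin{proof}
Suppose that a curve of degree $d\geq1$ has multiplicities $m_i$ at the $P_i$, with $\sum m_i\geq sd$.
The conditions on its equation are linear and defined over $K$.
So there is a form $G$ of degree $d$ over $\OO$, not divisible by $p$, with $\mult_{P_i}G\geq m_i$ for all $i$.
Its reduction $\overline G$ satisfies $\mult_{\overline P_i}\overline G\geq m_i$.

Let $\Gamma$ be an irreducible component of $\overline G=0$ over $\overline k$.
Take the member of the pencil which passes through a point of $\Gamma$ other than the $\overline P_i$.
By Lemma~\ref{lem:integral} and B\'ezout's theorem, either $\Gamma$ is this member, or
\[
\sum_i\mult_{\overline P_i}\Gamma<s\deg\Gamma.
\]
A member of the pencil is smooth at each $\overline P_i$, and for it the two sides are equal.
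Since $\sum m_i\geq sd$, all the components of $\overline G=0$ are members of the pencil.

Thus $d=sm$ for some $m\geq1$, and $\overline G$ has multiplicity exactly $m$ at each $\overline P_i$.
From $m_i\leq m$ and $\sum m_i\geq s^2m$, we get $m_i=m$ for all $i$.
This contradicts the injectivity of $\Phi_{sm,m}$.
\end{proof}

We now choose the points.
The polynomial $x^r-x-1$ is separable over $\Q$:
a multiple root would be $-r/(r-1)$, which is not a root of $rx^{r-1}-1$.
By Chebotarev's theorem, it has $r$ distinct roots in $\mathbb F_p$ for infinitely many $p$.
Take such a prime $p>s$, large enough for Lemma~\ref{lem:rank} if $s\geq3$, and put $\OO=\Z_{(p)}$.

Assume that $s\geq3$, and let $\xi,\eta$ be as in Lemma~\ref{lem:rank}.
We have $F_e=S_e$ for $e<s$.
By Lemma~\ref{lem:dual}, there are $c_1,c_2\in B=\mathbb F_p^r$ such that
\[
\rho(c_1u)=\xi(u),\qquad\rho(c_2u)=\eta(u)\qquad\text{for all }u\in S_{s-3}.
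\]
If $s=2$, we take any $c_1,c_2$.
The Jacobian matrix of $f$ is invertible at the $r$ common zeros modulo $p$.
Hence these zeros lift to points $Q_i\in\Z^2$ with $f_j(Q_i)\equiv p\,c_j(i)\pmod{p^2}$.
The same congruences hold for any $P_i\in Q_i+p^2\Z_{(p)}^2$.

For $0\leq a\leq s-3$, Lemma~\ref{lem:dual} identifies $B/F_{s+a}$ with $S_{s-3-a}^*$,
and this identifies $\Psi_{a,m}$ with $M_{a,m}$.
Proposition~\ref{prop:key} now shows that $\Phi_{d,m}$ is injective or surjective for each $d,m\geq1$.
This is (1).

If $s\geq4$, then
\[
\binom{sm+2}2-s^2\binom{m+1}2=1-\frac{s(s-3)m}2<0.
\]
So $\Phi_{sm,m}$ is injective for all $m\geq1$, and (2) follows from Lemma~\ref{lem:unequal}.

\smallskip
Theorem~\ref{thm:main} is proved.\hspace*{\fill}$\square$

\subsection{Strictly nef divisors}

Mumford constructed, on an irrational ruled surface, a divisor which has positive degree on every curve but is not ample
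\cite[Chapter~I, Example~10.6]{Hartshorne}.
Nagata's theorem gives such divisors on very general rational surfaces.
We obtain them over the prime field.

\begin{corollary}
Let $s\geq4$, and let $X$ be the blow-up of $\PP^2_\Q$ at the points of {\upshape Theorem~\ref{thm:A}}.
Let $H$ be the pull-back of a line, and let $E_i$ be the exceptional curves.
Then $L=sH-\sum E_i$ satisfies $L^2=0$ and $L\cdot C>0$ for every curve $C\subset X_{\mathbb C}$.
\end{corollary}

\begin{proof}
We have $L^2=s^2-r=0$ and $L\cdot E_i=1$. For any other irreducible curve, the assertion is \eqref{eq:Nagata}.
\end{proof}

\section{Explicit configurations}

The hypothesis of Corollary~\ref{cor:key} can be checked by hand.
This gives the following, which contains Theorem~\ref{thm:B}.

\begin{theorem}\label{thm:explicit}
$(1)$ Let $s\geq4$ and $r=s^2$. Let $p\nmid s(s-1)$ be a prime such that $x^r-x-1$ is separable modulo $p$.
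Then the $r$ points $(\alpha,\ \alpha^s+p/\alpha)$, where $\alpha^r=\alpha+1$, satisfy \eqref{eq:Nagata}.

$(2)$ The points in {\upshape Theorem~\ref{thm:B} (2)} lie on no hypersurface of degree at most $sm$
with multiplicity at least $m$ at each of them, for any $m\geq1$.
\end{theorem}

We verify the two assertions in the following two examples.

\begin{example}
Let $K$ be the splitting field of $x^r-x-1$.
By the assumptions, $p$ is odd and unramified in $K$.
Let $\OO$ be the localization of the ring of integers of $K$ at a prime above $p$.
The roots $\alpha$ are units and are distinct modulo $p\OO$.
So the points $P=(\alpha,\alpha^s+p/\alpha)$ satisfy \eqref{eq:hyp} for the polynomials \eqref{eq:pencil}.
We have
\[
f_1(P)=-p/\alpha,\qquad f_2(P)\equiv ps\,\alpha^{s(s-1)-1}\pmod{p^2}.
\]
In $B$, we have $y=x^s$ and $x^{r-1}=1+x^{-1}$. Hence
\[
c_1=1-x^{s-1}y^{s-1},\qquad c_2=s\,x^{s-1}y^{s-2}.
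\]
Since $2s-3>s$, these are linearly independent in $B/F_s$.
Corollary~\ref{cor:key} and Lemma~\ref{lem:unequal} give (1).

For $s=4$, we can take $p=5$.
Indeed, the derivative of $x^{16}-x-1$ modulo $5$ is $x^{15}-1$, and $x^{16}-x-1=x(x^{15}-1)-1$.
\end{example}

\begin{example}
Take $\OO=\Z_{(p)}$ and $f_j=\prod_{l=0}^{s-1}(x_j-l)$.
Since $p\geq s$, the points in Theorem~\ref{thm:B} (2) satisfy \eqref{eq:hyp}.
The polynomial $f_j$ vanishes at all of them except $(1+p)e_j$, where its value is $p$ times a unit.
Thus $c_j$ is a non-zero multiple of the characteristic function $\chi_j\in B$ of the grid point $e_j$.
Lagrange's interpolation formula shows that $\rho(\chi_j)\neq0$.

The condition $(n-1)(s-1)\geq3$ means that $s+1\leq N-1$.
Suppose that $u=\sum\gamma_j\chi_j$ lies in $F_s$. Then $x_lu\in F_{N-1}$ for each $l$, and so
\[
0=\rho(x_lu)=\gamma_l\,\rho(\chi_l).
\]
Hence $c_1,\ldots,c_n$ are linearly independent in $B/F_s$, and Corollary~\ref{cor:key} gives (2).

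For instance, take $\{0,1,2,3\}^2$, and move $(1,0)$ to $(6,0)$ and $(0,1)$ to $(0,6)$.
Then every curve with multiplicity at least $m$ at the sixteen points has degree at least $4m+1$.
\end{example}

\smallskip
Theorem~\ref{thm:explicit} is proved.\hspace*{\fill}$\square$

\begin{remark}\label{rem:limits}
The construction starts from a reduction on which $\sqrt r\,H-\sum E_i$ is the class of a fibre, and this requires $r$ to be a square.
For other $r\geq10$, we do not know whether points with algebraic coordinates can satisfy \eqref{eq:Nagata}.
The divided powers require characteristic zero.
In particular, the method does not address Keel's question \cite{Keel}
whether a strictly nef divisor on a smooth projective surface over $\overline{\mathbb F}_p$ must be ample.
\end{remark}

\end{document}
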